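\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Nm}{{\rm N}}

\begin{document}

\title[Weak approximation and curves on cubics]{Weak approximation for cubic hypersurfaces and curves over small finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth cubic hypersurface of dimension $\ge 2$ over a global field, if it has a rational point, satisfies weak approximation at all places of good reduction. Over function fields, this was known at places whose residue field has at least $11$ elements (\cite[Theorem~1.1]{TZ}). It follows that Koll\'ar's interpolation conjecture holds for cubic hypersurfaces over every finite field.
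\end{abstract}
\maketitle

\section{Introduction}
Let $X\subset \P^{n+1}$ be a smooth cubic hypersurface over a global field $K$. For a finite place $v$, let $K_v$ be the completion and $\sO_v$ its ring of integers. One says that $X$ has {\it good reduction} at $v$ if, in suitable coordinates, $X\otimes K_v$ is defined by a cubic form over $\sO_v$ whose reduction defines a smooth hypersurface. One says that $X$ satisfies {\it weak approximation} at a finite set $S$ of places if the map
$$X(K)\to \prod_{v\in S}X(K_v)$$
has dense image. Our main result has no hypothesis on the characteristic or on the residue fields.

\begin{thm}\label{thm1.1}
Let $X$ be a smooth cubic hypersurface of dimension $n\ge 2$ over a global field $K$, with $X(K)\neq\emptyset$. Then $X$ satisfies weak approximation at every finite set of places of good reduction.
\end{thm}

Approximation on cubic surfaces at good places with large residue field goes back to Swinnerton-Dyer \cite{SD01} for number fields, and to Hu \cite{Hu} for function fields. Tian and Zhang \cite[Theorem~1.1]{TZ} proved Theorem~\ref{thm1.1} when $K$ is a function field and the residue fields involved have at least $11$ elements. In higher dimension there are results at all places, under restrictions on the characteristic $p$: for $K=\F_q(t)$, $n\ge 6$, $p\ge 5$ in \cite{BV}, and for any function field, $n\ge 10$, $p\ge 7$ in \cite[Theorem~1.3]{TZ}.

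Koll\'ar \cite[Section~1]{Ko08} conjectured that a morphism from a finite subscheme of a smooth projective curve to a smooth Fano hypersurface over a finite field $\F_q$ always extends to the curve. Theorem~\ref{thm1.1}, applied to constant families, settles the conjecture in degree $3$.

\begin{thm}\label{thm1.2}
Let $X$ be a smooth cubic hypersurface of dimension $\ge 2$ over a finite field $k$. Let $C$ be a smooth projective curve over $k$ and $Z\subset C$ a finite subscheme. Then every $k$-morphism $Z\to X$ extends to a $k$-morphism $C\to X$. In particular, every map of sets $\P^1(k)\to X(k)$ is induced by a morphism $\P^1\to X$.
\end{thm}

The last assertion is \cite[Theorem~1.1]{Ko08} for $q\ge 8$, and the whole theorem follows from \cite{TZ} for $q\ge 11$. For separably rationally connected varieties, \cite{KS} interpolates points by rational curves once $q$ is large with respect to the data. We do not treat hypersurfaces of degree $\ge 4$.

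The proof reduces to large residue fields by quadratic descent: the line through two conjugate points of $X$ meets $X$ in a rational point. This method is taken from \cite{Ko08}, \cite{Hu} and \cite{TZ}. There, one needs a line in the special fiber which cuts out a given point and two conjugate ones. Over small fields such a line need not exist. The new step is Claim~\ref{claim2.2}, which finds the line over the local field instead. The Chevalley--Warning congruence yields a line in the special fiber which does not split in the naive way. It may be tangent to the cubic, or lie on it, and we show that it lifts as required in every case. For large residue fields we replace the deformation of combs in \cite{Hu} and \cite{TZ} by an iterate of the parametrization of \cite{Ko02}, so that number fields and function fields are treated together. The idea of iterating a parametrization to make its fibers geometrically irreducible appears in \cite{DSW} for del Pezzo surfaces of degree $2$.

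\section{Construction of conjugate points}
In this section we express a general local point as the third point on the line through two conjugate points.

We first fix notation, over an arbitrary field. Let $X\subset\P^{n+1}$, $n\ge2$, be smooth and defined by a cubic form $f$. Points are geometric points unless a field is specified, and the same letter denotes a point and a vector representing it. Put $D(x,y)=\sum_i y_i\,\partial_if(x)$. In any characteristic,
\begin{equation}\label{2.1}
f(sx+ty)=s^3f(x)+s^2t\,D(x,y)+st^2D(y,x)+t^3f(y).
\end{equation}
The tangent hyperplane $T_x$ at $x\in X$ has equation $D(x,-)=0$. Call $x,y\in X$ {\it transversal} if $D(x,y)D(y,x)\ne0$. By \eqref{2.1} this means that the line through them meets $X$ in three distinct points. The third one is
\begin{equation}\label{2.2}
x*y=D(y,x)\,x-D(x,y)\,y.
\end{equation}
Any two of the three points are transversal, and $*$ applied to them gives the remaining one. Thus $\sigma_y: x\mapsto x*y$ is an involution of the open subset $X_y\subset X$ of points transversal to $y$. Likewise $(x,y)\mapsto(x*y,y)$ is an involution of the variety of transversal pairs, so $*$ is a smooth morphism from this variety to $X$.

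\begin{claim}\label{claim2.1}
For every vector $y\ne0$, the quadratic form $D(-,y)$ is non-zero.
\end{claim}
\begin{proof}
Otherwise we may assume $\partial_0f=0$. Then $f,\partial_1f,\dots,\partial_{n+1}f$ have no common zero in $\P^{n+1}$, so they form a regular sequence. Its relations are generated by the Koszul relations, which have degree $\ge4$. But Euler's formula $3f-\sum_{i\ge1}x_i\partial_if=0$ is a non-trivial relation of degree $3$.
\end{proof}

As $X$ lies on no quadric, it follows that $X_y$ is dense in $X$ for {\it every} $y\in X$. It also follows that the image of the Gauss map $\gamma: x\mapsto T_x$ lies in no hyperplane. The map $\gamma$ is finite, since it is given by a base point free system of quadrics.

The variety of lines on $X$ has dimension $2n-4$ (\cite{AK}). Hence the points through which these lines form a family of dimension $\le n-3$ constitute a dense open subset $X^\circ\subset X$. For $n=2$ it is the complement of the $27$ lines.

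Now let $F$ be a non-archimedean local field, with ring of integers $\sO$, uniformizer $\pi$ and residue field $k$ of characteristic $p$. Let $F'\supset F$ be the unramified quadratic extension, $\sO'$ its ring of integers and $x\mapsto x^c$ the conjugation. We use Hensel's lemma in the following form.
\begin{itemize}
\item[(H)] If an $\sO$-scheme $Y$ of finite type is smooth of relative dimension $m$ at some $k$-point, then $Y(F)$ is non-empty, and its Zariski closure has dimension $\ge m$.
\end{itemize}

\begin{claim}\label{claim2.2}
Assume that $X/F$ has good reduction. For every $y\in X^\circ(F)$ there is a point $x\in X(F')$, transversal to $x^c$, with $x*x^c=y$.
\end{claim}
\begin{proof}
Take $f$ over $\sO$ with smooth reduction $X_k$, and choose coordinates $(z:u)=(z:u_0:\dots:u_n)$ over $\sO$ in which $y=(1:0)$. Then
$$f=z^2f_1(u)+zf_2(u)+f_3(u),$$
where $f_i$ has degree $i$, and $f_1$ is non-zero modulo $\pi$. We have
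\begin{equation}\label{2.3}
f(s,tu)=t\,g_u(s,t),\qquad g_u=f_1(u)s^2+f_2(u)st+f_3(u)t^2 .
\end{equation}
Call a non-zero binary quadratic form over $F$ {\it inert} if its roots are two distinct conjugate points of $\P^1(F')$. It is enough to find $u\in F^{n+1}$ for which $g_u$ is inert: a root $(s:t)$ then gives the point $x=(s:tu)$.

Fix representatives of the points $u\in\P^n(k)$, and count the pairs $(u,(s:t))$ in $\P^n(k)\times\P^1(k)$ with $g_u(s,t)=0$. Those with $t\ne0$ correspond to the $k$-points of $X_k$ other than the reduction of $y$. Those with $t=0$ correspond to the $k$-points of the hyperplane $f_1=0$. As $3<n+2$, the Chevalley--Warning theorem gives for the total
\begin{equation}\label{2.4}
|X_k(k)|-1+|\P^{n-1}(k)|\equiv1\ {\rm mod}\ p .
\end{equation}
If each $g_u$ had exactly two roots in $\P^1(k)$, the total would be $2|\P^n(k)|\equiv2$. So there is $\bar u\in\P^n(k)$ such that $g_{\bar u}$ is irreducible, or is non-zero with a double root, or is zero.

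We may assume $\bar u_0=1$, and we work in the chart $\A^n=\{u_0=1\}$. Over $k$ one has
\begin{equation}\label{2.5}
d\big(g_u(s,t)\big)\neq0\ \text{ at each point of }\ \{g_u(s,t)=0\}\subset\A^n\times\P^1 .
\end{equation}
Indeed, for $t\ne0$ this is the smoothness of $X_k$. For $t=0$, the affine linear function $f_1$ is non-zero and vanishes at the point, so $df_1\ne0$. We now treat the three cases.

{\it (a) The form $g_{\bar u}$ is irreducible.} Then $g_u$ is inert for any lift $u$ of $\bar u$.

{\it (b) The form $g_{\bar u}$ is non-zero with a double root.} A change of $(s,t)$ by ${\rm GL}_2(\sO)$ affects neither inertness nor \eqref{2.5}. So we may write
$$g_u(s,1)=\alpha(u)s^2-\beta(u)s+\delta(u),\qquad \alpha(\bar u)\neq0,\quad \beta(\bar u)=\delta(\bar u)=0 .$$
By \eqref{2.5}, $d\delta\ne0$ at $\bar u$. Regard $\sO'$ as an affine plane over $\sO$, with coordinate $\xi$, and define $Y\subset\A^n\times\A^2$ by
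\begin{equation}\label{2.6}
\alpha(u)\ne0,\qquad \alpha(u)\Tr(\xi)=\beta(u),\qquad \alpha(u)\Nm(\xi)=\delta(u).
\end{equation}
At $(\bar u,0)$, the two equations have differentials $\alpha(\bar u)\,d\Tr-d\beta$ and $-d\delta$. These are independent, because $\Tr$ is non-zero modulo $\pi$. Thus $Y$ is smooth of relative dimension $n$ at this point. The projection $Y\to\A^n$ has finite fibers, so by (H) the image of $Y(F)$ is Zariski dense in $\A^n_F$. Since $X_y$ is dense in $X$, the form $g_u$ has distinct roots for general $u$. So there is $(u,\xi)\in Y(F)$ such that $g_u(s,1)=\alpha(u)(s-\xi)(s-\xi^c)$ has distinct roots. This form is inert.

{\it (c) The form $g_{\bar u}$ is zero.} By \eqref{2.5}, the binary forms $(\partial g_u/\partial u_i)(\bar u)$, $1\le i\le n$, have no common root over $\bar k$. Hence two of them, say $h_1$ and $h_2$, are linearly independent. Choose $\omega\in\sO'\setminus\sO$ of trace $1$. The three forms
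$$\Nm(s-\pi\omega t),\qquad \Nm(t-\pi\omega s),\qquad \Nm(s-\omega t)$$
are inert. Their reductions $s^2$, $t^2$, $s^2-st+\Nm(\omega)t^2$ are a basis of the space of binary quadratic forms over $k$. So one of them, call it $g$, has reduction outside the span of $h_1,h_2$. Define $Y\subset\A^n\times\A^1$, with coordinates $(u,\lambda)$, by the three equations
\begin{equation}\label{2.7}
g_u=\lambda g .
\end{equation}
By the choice of $g$, their Jacobian has rank $3$ at $(\bar u,0)$. By (H), the Zariski closure of $Y(F)$ has dimension $\ge n-2$. On the other hand, the locus $\lambda=0$ in $Y\otimes F$ parametrizes lines on $X$ through $y$. As $y\in X^\circ$, it has dimension $\le n-3$, and it is empty for $n=2$. So there is $(u,\lambda)\in Y(F)$ with $\lambda\neq0$, and then $g_u$ is inert.
\end{proof}

\section{Construction of parametrizations}
In this section we construct a rational map from an affine space to $X$ which is surjective on local points when the residue field is large.

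Let the base field again be arbitrary. For $P\in X$, let $V_P$ be the vector space $\{u:\ D(P,u)=0\}$. For $u\in V_P$, the vector
\begin{equation}\label{3.1}
\tau_P(u)=f(u)\,P-D(u,P)\,u
\end{equation}
is a zero of $f$ by \eqref{2.1}. For $P,P'\in X$ we set, as in \cite{Ko02},
\begin{equation}\label{3.2}
\psi: V_P\times V_{P'}\dashrightarrow X,\qquad \psi(u,u')=\tau_P(u)*\tau_{P'}(u').
\end{equation}
This is defined where the two vectors are non-zero and represent transversal points. Let $\Omega\subset X\times X$ be the set of pairs $(P,P')$ for which $\psi$ is defined and smooth at some point.

\begin{claim}\label{claim3.1}
The set $\Omega$ is open and dense.
\end{claim}
\begin{proof}
The spaces $V_P\times V_{P'}$ form a vector bundle over $X\times X$. The locus in it where $\psi$ is defined and has surjective differential along the fiber is open, hence so is its image $\Omega$. We have to show that $\Omega$ is not empty, and we may take the field algebraically closed.

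For $x\in X^\circ$ consider the divisor $\Pi_x=\{P\in X:\ D(P,x)=0\}$ and its open subset $\Pi_x'$ defined by $D(x,P)\ne0$. By \eqref{2.1}, a point of $\Pi_x\setminus\Pi'_x$ is $x$ or lies on a line of $X$ through $x$. Such points form a set of dimension $\le n-2$, so $\Pi_x'$ is dense in $\Pi_x$.

Let $P\in\Pi_x'$. Then $x\in T_P$, and $T_P\ne T_x$ because $P\notin T_x$. So $X\cap T_P$ is smooth at $x$, and its tangent space there is a hyperplane $H_P$ in the tangent space of $X$. On the cone over $X\cap T_P$ we have $\tau_P(u)=-D(u,P)u$. Therefore $\tau_P$ is defined at the vector $x\in V_P$, sends it to the point $x$, and the image of its differential contains $H_P$.

We show that for general $x$ the hyperplane $H_P$ varies with $P\in\Pi'_x$. If it does not, all the $T_P$ with $P\in\Pi_x$ contain one linear space $\Lambda_x\ni x$ of codimension $2$. Then $\gamma(\Pi_x)$ lies in the line dual to $\Lambda_x$. Since $\gamma$ is finite, this forces $n=2$, and the dual line lies on the surface $\gamma(X)$. This surface is not a plane, so its lines form a family of dimension $\le1$. The lines $\Lambda_x$ thus belong to a family of dimension $\le 1$. Each of them meets $X$ in finitely many points, as $x\in X^\circ$. Hence the points $x$ in question lie on a curve.

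Now take a general transversal pair $(x,x')$, and fix $P'\in\Pi'_{x'}$. For $P\in\Pi'_x$, the image of $d\psi$ at $(x,x')$ contains
$$d\sigma_{x'}(H_P)+d\sigma_x(H_{P'}).$$
Both summands are hyperplanes in the tangent space of $X$ at $x*x'$. We can choose $P$ so that they differ, and then $(P,P')\in\Omega$.
\end{proof}

Let $(P,P')\in\Omega$, and let $U\subset V_P\times V_{P'}$ be the non-empty open set on which $\psi$ is defined and smooth. On the open subset of $U\times U$ where $\psi(a)$ and $\psi(b)$ are transversal, we have the smooth morphism
\begin{equation}\label{3.3}
\Psi(a,b)=\psi(a)*\psi(b).
\end{equation}

\begin{claim}\label{claim3.2}
There is a dense open subset $X'\subset X$ over which the fibers of $\Psi$ are non-empty and geometrically irreducible.
\end{claim}
\begin{proof}
We may take the field algebraically closed. Put $U_y=\psi^{-1}(X_y)$. The fiber $\Psi^{-1}(y)$ is the fiber product of the two morphisms $\psi$ and $\sigma_y\psi$ from $U_y$ to $X_y$. It is smooth over $X_y$, so it is enough to see that its generic fiber over $X_y$ is irreducible.

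Let $M$ be the function field of $X$, and $E$ the algebraic closure of $M$ in the function field of $U$. As $\psi$ is smooth, $E/M$ is finite separable, and the generic fiber of $\psi$ is a geometrically irreducible variety over $E$. It therefore suffices that $E\otimes_M\sigma_y^*E$ be a field. Let $\tilde E$ be the Galois closure of $E/M$. We show that, inside a separable closure of $M$,
\begin{equation}\label{3.4}
\tilde E\cap\sigma_y^*\tilde E=M\quad\text{for general }y .
\end{equation}

Let $B\subsetneq X$ be a closed subset outside which $\tilde E$ is unramified. The hypersurface $X$ is simply connected (\cite[XII]{SGA2}). By purity of the branch locus (\cite[X,~3.1]{SGA1}), each of the finitely many fields $E_1$ with $M\subsetneq E_1\subset\tilde E$ is ramified along some prime divisor $B_1\subset X$. Choose a point $b\in B_1$. Since $\sigma_b$ is an involution of the dense open set $X_b$, a general $y$ is transversal to $b$ and satisfies $\sigma_y(b)=\sigma_b(y)\notin B$. For such $y$, the extension $\sigma_y^*\tilde E$ is unramified near $b$, hence along $B_1$, and so it does not contain $E_1$. This proves \eqref{3.4}.
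\end{proof}

We iterate once more and set
\begin{equation}\label{3.5}
\Phi(a_1,a_2,a_3,a_4)=\big(\psi(a_1)*\psi(a_2)\big)*\big(\psi(a_3)*\psi(a_4)\big).
\end{equation}
This is a morphism $W\to X$, where $W$ is the open subset of the affine space $(V_P\times V_{P'})^4$ on which all the operations are defined. It depends only on $X$, $P$ and $P'$, and not on the coordinates or on the scaling of $f$.

\begin{claim}\label{claim3.3}
Let $X$ have good reduction $X_k$ over a non-archimedean local field $F$. Let $P,P'\in X(F)$ reduce to a point of $\Omega\subset X_k\times X_k$. Then $\Phi: W(F_1)\to X(F_1)$ is surjective for every finite unramified extension $F_1\supset F$ of large enough degree.
\end{claim}
\begin{proof}
By the Lang--Weil estimate \cite{LW}, a morphism of finite type $k$-schemes with non-empty, geometrically irreducible fibers is surjective on $k_1$-points for every large enough finite field $k_1\supset k$. We apply this to two morphisms in the special fiber. The first is $\Psi$ over the open set $X'\subset X_k$ of Claim~\ref{claim3.2}. The second is the projection to $y$ of
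$$\{(x,y)\in X'\times X_k:\ x\text{ is transversal to }y,\ x*y\in X'\},$$
whose fibers are dense open subsets of $X_k$. Thus for large $k_1$, each $k_1$-point of $X_k$ is $x*x'$ with $x,x'\in X'(k_1)$, and both $x$ and $x'$ are images of $k_1$-points under $\Psi$. So each $k_1$-point of $X_k$ is the image of a $k_1$-point at which the reduction of $\Phi$ is defined and smooth.

Represent $P,P'$ by primitive vectors. Then $V_P$ and $V_{P'}$ are free $\sO$-modules, and the formulas \eqref{2.2}, \eqref{3.1}, \eqref{3.5} define $\Phi$ over $\sO$. A morphism of smooth $\sO$-schemes is smooth wherever its special fiber is. As $X$ is projective, each of its $F_1$-points is integral, and Hensel's lemma lifts it through $\Phi$.
\end{proof}

\section{Proof of Theorems \ref{thm1.1} and \ref{thm1.2}}
We now combine the two constructions. Let $X/K$ be as in Theorem~\ref{thm1.1}, and let $S$ be a non-empty finite set of places of good reduction. For a finite extension $L\supset K$ we write $S_L$ for the set of places above $S$. They are again places of good reduction.

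\begin{claim}\label{claim4.1}
Let $L\supset K$ be a separable quadratic extension in which every $v\in S$ is split or inert. If $X\otimes L$ satisfies weak approximation at $S_L$, then $X$ satisfies weak approximation at $S$.
\end{claim}
\begin{proof}
As $X^\circ(K_v)$ is dense in $X(K_v)$, it is enough to approximate points $y_v\in X^\circ(K_v)$. Let $c$ be the conjugation of $L/K$. For each $v\in S$ there is $x_v\in X(L\otimes_KK_v)$, transversal to $x_v^c$, with
\begin{equation}\label{4.1}
x_v*x_v^c=y_v .
\end{equation}
If $v$ is inert, this is Claim~\ref{claim2.2}. If $v$ is split, then $c$ exchanges the factors of $X(K_v)\times X(K_v)$, and we take $x_v=(a,a*y_v)$ for any $a\in X_{y_v}(K_v)$. Choose $x\in X(L)$ close to all the $x_v$. Then $x$ and $x^c$ are transversal. The point $x*x^c$ is fixed by $c$, so it lies in $X(K)$, and it is close to the $y_v$ by \eqref{4.1}.
\end{proof}

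We may thus replace $(K,S)$ by $(L,S_L)$ for such an $L$, finitely many times. There is always an $L$ in which all places of $S$ are inert: adjoin a root of a monic quadratic polynomial which is integral at each $v\in S$ and has irreducible reduction there. So we may make all the residue fields $k_v$, $v\in S$, as large as we please.

Fix $O\in X(K)$. For $v\in S$, let $\Omega_v$ be the open set of Claim~\ref{claim3.1} for the reduction of $X$ at $v$. Let $O_v$ be the reduction of $O$, and put $\sigma_v=\sigma_{O_v}$. Consider the pairs $(a,a')$ of points of the reduction, both transversal to $O_v$, such that
\begin{equation}\label{4.2}
\{a,\sigma_va\}\times\{a',\sigma_va'\}\subset\Omega_v .
\end{equation}
They form a dense open subset of a geometrically irreducible variety. After enlarging the residue fields, we can choose such a pair $(a_v,a'_v)$ over $k_v$ for each $v\in S$.

The lines through $O$ form a projective space over $K$. So one of its $K$-points is a line which reduces, for each $v\in S$, to the line through $O_v$ and $a_v$. It meets $X$ in $O$ and two further points. By Hensel's lemma these are distinct, are defined over $K_v$, and reduce to $a_v$ and $\sigma_va_v$. Hence they are defined over $K$, or over a quadratic extension in which all $v\in S$ split. Let $P$ be one of them, and construct $P'$ in the same way from the $a'_v$. After at most two more applications of Claim~\ref{claim4.1}, we have $P,P'\in X(K)$. By \eqref{4.2}, the pair $(P,P')$ reduces to a point of $\Omega_v$ at {\it every} place $v$ of the new set $S$.

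We keep $P,P'$ fixed and enlarge the residue fields a last time. By Claim~\ref{claim3.3}, the $K$-morphism $\Phi: W\to X$ then induces a continuous surjection
$$\prod_{v\in S}W(K_v)\to\prod_{v\in S}X(K_v).$$
As $W$ is open in an affine space, $W(K)$ is dense in the source. So $\Phi(W(K))$ is dense in the target, and Theorem~\ref{thm1.1} is proved.

For Theorem~\ref{thm1.2} we may assume that $C$ is connected. Put $K=k(C)$. Then $X\otimes_kK$ has good reduction everywhere, and it has a rational point by the Chevalley--Warning theorem. Write $Z=\sum_{v\in S}m_vv$. Since $X$ is smooth, the given morphism $Z\to X$ lifts to points $y_v\in X(\sO_v)$. Theorem~\ref{thm1.1} gives a point of $X(K)$, that is, a morphism $C\to X$, which agrees with $y_v$ modulo the $m_v$-th power of the maximal ideal for all $v\in S$. It is the required extension. \qed

\section{Local fields}
\begin{rmk}\label{rmk5.1}
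Let $X$ be a smooth cubic hypersurface of dimension $\ge2$ with good reduction over a non-archimedean local field $F$. Then there are an open subset $W$ of an affine space over $F$ and a morphism $W\to X$ which is surjective on $F$-points. In particular, $R$-equivalence is trivial on $X(F)$. For $p$-adic surfaces, this triviality is due to Swinnerton-Dyer \cite{SD81} apart from three exceptional types, and some of the exceptional surfaces are treated in \cite{KSH}.
\end{rmk}
\begin{proof}
By Claims~\ref{claim3.1} and \ref{claim3.3}, the assertion holds over the unramified extension of degree $2^m$ for large $m$. So it is enough to descend it from the unramified quadratic extension $F'$ to $F$. Let $\Phi': W'\to X\otimes F'$ be surjective on $F'$-points. The Weil restriction of $W'$ is open in an affine space over $F$. On an open subset of it, $w\mapsto\Phi'(w)*\Phi'(w)^c$ defines an $F$-morphism $\Theta$ to $X$. By Claim~\ref{claim2.2}, its image on $F$-points contains $X^\circ(F)$. Each $y\in X(F)$ is $x*x'$ with $x,x'\in X^\circ(F)$, because $X(F)$ is Zariski dense and $\sigma_y$ is birational. Hence $(w_1,w_2)\mapsto\Theta(w_1)*\Theta(w_2)$ is surjective on $F$-points. Finally, any two points of $W(F)$ lie on a line, which gives a morphism $\P^1_F\to X$ through their images.
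\end{proof}

\end{document}
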